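# The geometric Lang conjecture for very general hypersurfaces and complete intersections of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n$ be a very general hypersurface of degree $d\ge n+2$, with $n$ larger than an absolute constant. We prove that $X$ contains no elliptic curves, and that its rational curves are rational normal curves of degree at most $(n-4)/(d-n-1)$. Outside the closure of their union, $X$ is algebraically hyperbolic and every subvariety is of general type. In large dimension, this proves conjectures of Lang and Voisin throughout the general type range. The same holds for complete intersections of any fixed codimension.

## 1. Introduction

We work over $\mathbb C$. Let $X\subset\mathbb P^n$ be a very general complete intersection of multidegree $d_1\ge\dots\ge d_c\ge2$, and put $d=\sum d_i$. Then $X$ is of general type exactly when $d\ge n+2$. In this range three things are expected.

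* The subvarieties that are not of general type lie in a proper closed subset (Lang [La]).
* Outside a proper closed subset, curves satisfy $2g-2\ge\varepsilon\deg$, where $g$ is the geometric genus.
* Rational curves have bounded degree (Voisin [V2, Conjecture 3.9], for $c=1$).

**Previous results.** When $X$ contains no lines, much is known from work starting with Clemens, Ein and Voisin [Cl, E, V1]. Lou and Zhao [LZ] recently completed the classification of algebraically hyperbolic very general hypersurfaces. Day and Raha [DR] proved algebraic hyperbolicity for $d\ge2n-c$. Bastianelli and Pacienza [BP] obtained the sharp bound $d\ge 2n-c-1$ when $n\ge\max(2c+2,c+5)$.

Less is known in lower degree. Building on Clemens–Ran [ClR] and Riedl–Yang [RY], Coskun and Riedl [CR] proved for hypersurfaces that all rational curves are lines if $d\ge3n/2$. They also proved algebraic hyperbolicity outside the lines if $d\ge(3n+2)/2$. Abe [A] improved the Clemens–Ran bound for subvarieties of geometric genus zero, and [BP] treats complete intersections with $d$ at least about $(3n-c)/2$. To my knowledge, all established results require $d-n$ to grow linearly with $n$. The preprint [W] announces a degree bound for rational curves, but the later papers [RY, BP] treat Voisin's conjecture as open. We do not use [W].

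**New result.** A *rational normal curve* is an integral curve of degree $a$ spanning a $\mathbb P^a$. Let $R(X)$ be the closure of the union of the rational normal curves in $X$ of degree at most
$$a_{\max}=\frac{n-c-3}{d-n-1}.$$
Since $X$ is not uniruled, $R(X)\ne X$.

**Theorem 1.1.** *For each $c\ge1$ there are $n_0$ and $\varepsilon>0$ with the following property. Let $X\subset\mathbb P^n$ be a very general complete intersection of codimension $c$, with $n\ge n_0$ and $d\ge n+2$.*

1. *Every integral curve $C\subset X$ not contained in $R(X)$ satisfies $2g(C)-2\ge\varepsilon\,K_X\cdot C$.*
2. *Every subvariety $Y\not\subset R(X)$ of dimension $r\ge1$ is of general type. Its resolution satisfies $\operatorname{vol}(K_{\widetilde Y})\ge\varepsilon^r\,K_X^r\cdot Y$.*
3. *Every integral curve in $X$ of geometric genus at most $1$ is a rational normal curve of degree at most $a_{\max}$.*

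The bound $d\ge n+2$ is optimal, and $a\le a_{\max}$ is exactly the range in which rational curves have nonnegative expected dimension. The theorem identifies Lang's exceptional set as $R(X)$. Together with Ein's theorem, which covers $d\ge 2n$, it proves the conjectures of Lang and Voisin for very general hypersurfaces for all but finitely many pairs $(n,d)$. We do not compute $n_0$, and the theorem says nothing about $n<n_0$.

**Method.** We regard a curve $x:C\to X$ of small genus as a point over the field $\mathbb C(C)$. We study the successive minima of the forms vanishing at this point. The variational method of [Cl, E, V1], combined with a slope argument of Grauert–Mülich type, gives a self-improving inequality between these minima (§3). This forces almost all forms of degree $d_1$ through $x$ to have very small height (§4). From those forms we construct a low-degree curve in $X$ through $x$ (§5), which must be a rational normal curve (§6).

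## 2. Heights and minima

### 2.1. Heights

Let $C$ be a smooth projective curve, $L=\mathbb C(C)$, and $x:C\to\mathbb P^n$ a map of degree $e>0$. Write $\mathcal O(k)=x^*\mathcal O(k)$. **All degrees on $C$ are divided by $e$.** On a finite cover we also divide by the degree of the cover.

"Slopes" means Harder–Narasimhan slopes. They add under tensor products. Let $S_k$ be the space of forms of degree $k$ in $z_0,\dots,z_n$. We often suppress extension of scalars.

For a constant vector space $W$, identify a subspace $J\subset W\otimes L$ with the subbundle of $W\otimes\mathcal O_C$ that it defines. Its *height* is $h(J)=-\deg J\ge0$. The height of a vector or form $P$ is that of the line $\langle P\rangle$. The height of a variety $Z\subset\mathbb P^N_L$ is the normalized intersection number $H^{\dim Z+1}$ on its closure in $C\times\mathbb P^N$. For a hypersurface this is the height of its equation. Note that $h(x)=1$.

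Heights and slopes are unchanged by finite extension of $L$ and by extension of the constants. We use the following standard facts.

**(F1)** We have $h(J+J')\le h(J)+h(J')$ and $h(J^\perp)=h(J)$. For forms, $h(PP')=h(P)+h(P')$. Images and preimages of $J$ under constant linear maps have height at most $h(J)$. The slopes of $J$ lie in $[-h(J),0]$. A subsheaf of a nef bundle has degree at most that of the bundle.

**(F2)** (Bézout.) If a form $G$ does not vanish on the integral variety $Z$, then
$$h(Z\cdot G)\le\deg G\cdot h(Z)+\deg Z\cdot h(G).$$
In particular, let $Z$ be a curve and let $G$ vanish at a point of $Z$ of height $1$. If the right side is less than $1$, then $G$ vanishes on $Z$.

**(F3)** (Absolute Siegel lemma; compare [RT].) If all slopes of $J$ exceed $-\sigma$, then $J$ is spanned over $\bar L$ by vectors of height less than $\sigma$. Hence, for any $J$, such vectors span a subspace of codimension at most $h(J)/\sigma$ in $J$.

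Indeed, on the bundle of lines in $J$, the class $\mathcal O(1)-\sigma e\cdot(\text{fibre})$ is not pseudoeffective, by the bound on the slopes of the symmetric powers of $J^*$. By [BDPP] it is negative on a covering family of curves. These curves give the required vectors.

For forms $P,P'$ not vanishing at $x$, let $\omega(P,P')$ be the degree of the common zero divisor of the evaluation maps $\langle P\rangle\to\mathcal O(\deg P)$ and $\langle P'\rangle\to\mathcal O(\deg P')$. It is zero when $P'$ is a general constant form.

**(F4)** Let $J\subset S_1$, and suppose that $J\to\mathcal O(1)$ is nonzero, with zero divisor of degree $\omega$. Then there are $P,P'\in J$ of height at most $h(J)$, not vanishing at $x$, with $\omega(P,P')\le\omega$. One takes two general sections of the globally generated bundle $J\otimes\det J^{-1}=\bigwedge^{\operatorname{rk}J-1}J^*$.

### 2.2. Minima

Let $M_k=\ker(S_k\otimes\mathcal O_C\to\mathcal O(k))$. The *minima* of a bundle are the negatives of its slopes, counted with multiplicity. The minima of $M_k$ are nonnegative and have sum $k$. Denote those of $M_1$ by
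$$\mu=\mu_1\ge\dots\ge\mu_n.$$
Since $M_1\otimes S_{k-1}\to M_k$ is onto, all minima of $M_k$ are at most $\mu\le1$.

Let $I_k(\tau)\subset M_k$ be the Harder–Narasimhan piece formed by the minima at most $\tau$. The quotient $N_k(\tau)=M_k/I_k(\tau)$ has all slopes less than $-\tau$, and has rank at most $k/\tau$. By slopes, $I(\tau)=\bigoplus_k I_k(\tau)$ is an ideal. Put
$$\delta_k(\tau)=h(I_k(\tau)),\qquad D_k(\tau)=k-\delta_k(\tau)=-\deg N_k(\tau).$$
Summing over the minima $\lambda$ of $M_k$, put also
$$\Phi_k(\tau)=\sum(\lambda-\tau)_+=\max_{J\subset M_k}\big(k-h(J)-\tau\operatorname{codim}J\big).\tag{2.1}$$
The maximum is attained at $J=I_k(\tau)$.

**Lemma 2.1.** *Let $k,k'\le m\le k+k'$. Let $P,P'$ be forms over $L$ of degrees $m-k$ and $m-k'$, not vanishing at $x$. Let $-\nu(P)$ be the degree of the image of $\langle P\rangle\otimes M_k$ in $N_m(\tau)$, and define $\nu(P')$ likewise. Then*
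$$D_m(\tau)\le\omega(P,P')+\nu(P)+\nu(P').$$

*Proof.* Put
$$J=I_m(\tau)+PM_k+P'M_{k'},\qquad \tilde J=I_m(\tau)+PS_k+P'S_{k'}.$$
Choose $Q\in S_{k+k'-m}$ with $Q(x)\neq0$. Subtracting multiples of the relation $P(QP')-P'(QP)=0$ shows that $J=\tilde J\cap M_m$. The image of $\tilde J$ in $\mathcal O(m)$ has degree at least $m-\omega(P,P')$. Hence $h(J)\ge m-\omega(P,P')$.

The two images in $N_m(\tau)$ intersect in a sheaf of degree at most $0$. So their sum has degree at least $-\nu(P)-\nu(P')$. Its saturation is $J/I_m(\tau)$, which has degree $\delta_m(\tau)-h(J)$. The inequality follows. ∎

**Lemma 2.2.** *Suppose that $\delta_k(\tau)>0$, and put $q=\lceil\mu(1+k/\tau)/\delta_k(\tau)\rceil$. Then $D_m(\tau)\le qD_k(\tau)$ for all $m\ge k$.*

*Proof.* We omit $\tau$ from the notation. If $P$ in Lemma 2.1 is constant, its image is a quotient of $N_k$, so $\nu(P)\le D_k$. General constant $P,P'$ therefore give $D_m\le D_k+D_{k'}$. By induction, this proves the claim for $k\le m\le qk$.

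The bundle $S_k/I_k$ has degree $\delta_k$ and rank at most $1+k/\tau$. So its maximal destabilizing subbundle $E$ has slope at least $\mu/q>0$. In particular $E\not\subset N_k$, so $E$ contains the class of a form $P$ with $P(x)\ne0$.

The bundle $E^{\otimes q}\otimes M_1$ has nonnegative slopes, so it maps to zero in $N_{qk+1}$. Thus $P^qM_1\subset I(\tau)$. For $m>qk$, apply Lemma 2.1 to $P^q$ and a general constant form of degree $m-qk$. Since $\nu(P^q)=0$, we get $D_m\le D_{qk}\le qD_k$. ∎

## 3. The variational inequality

Consider the $L$-space $M_1^{\oplus(n+1)}$ of derivations $v=\sum\ell_i\,\partial/\partial z_i$ with $\ell_i\in M_1$. For $\sigma>0$, let $\kappa(\sigma)$ be the codimension of the subspace
$$\mathfrak a(\sigma)=\{v:\ vI_k(t)\subset I_k(t+\sigma)\text{ for }k=1,2\text{ and all }t\ge0\}.$$
The function $\kappa$ is nonincreasing. Every endomorphism of $M_1$ is induced by some $v$, so $\kappa(\sigma)\ge\#\{(i,l):\mu_i-\mu_l>\sigma\}$. Therefore
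$$\int_\tau^\infty\kappa\ \ge\ \sum_{i,l}(\mu_i-\mu_l-\tau)_+=\sum_l\Phi_1(\tau+\mu_l).\tag{3.1}$$
Put $\Phi=\sum_{i=1}^c\Phi_{d_i}$.

We take "very general" to mean that the coefficients of the equations $F=(F_1,\dots,F_c)$ of $X$ are algebraically independent over $\mathbb Q$. Any finite collection of algebraic data on $X$ is defined over a finitely generated field. It therefore spreads out over a smooth base that is submersive over $\mathbb S=\bigoplus S_{d_i}$. We assume $n\ge 2c$, so that $d_1\ge3$ and $F$ has finite stabilizer in $\mathrm{GL}_{n+1}$.

**Proposition 3.1.** *Let $Y$ be smooth and projective of dimension $r\geq1$, and let $f:Y\to X$ be birational onto its image. Let $A$ be ample on $Y$, and put*
$$\gamma=\frac{K_Y\cdot A^{r-1}}{f^*H\cdot A^{r-1}}.$$
*Let $C\subset Y$ be a general complete intersection curve of sufficiently high multiples of $A$, with $C=Y$ if $r=1$. Then $x=f|_C$ satisfies*
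$$\Phi(\tau)\ge d-n-1-\gamma-n\tau+\int_\tau^\infty\kappa(\sigma)\,d\sigma\qquad\text{for all }\tau>0.$$

*Proof.* Define $M_k$, $I_k(t)$, $\Phi$ and $\kappa$ on $Y$, using $A$-slopes normalized by $f^*H\cdot A^{r-1}$. By [MR], Harder–Narasimhan filtrations restrict to those on $C$. So $\Phi$ is unchanged by restriction, and $\kappa$ cannot increase. It suffices to prove the inequality on $Y$, where we may ignore subsets of codimension two.

Spread out $Y$, $f$ and the filtrations of $M_1$ and $M_2$. Cut the base down to a slice transverse to the orbit of $F$, and translate the family by $\mathrm{GL}_{n+1}$. This gives an equivariant family $\mathcal Y\to B$, with equivariant filtrations, such that $B\to\mathbb S$ is étale at our point.

The bundle $T=T_{\mathcal Y}|_Y$ is an extension of $\mathbb S\otimes\mathcal O_Y$ by $T_Y$. By equivariance it surjects onto $f^*T_{\mathbb P^n}$. The kernel $K$ has degree $-(n+1+\gamma)$. Differentiating the coefficients of $F$ gives an injection $K\to\bigoplus M_{d_i}$ of corank $n-c-r\le n$.

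Let $K(\sigma)\subset K$ be the piece formed by the minima at most $\sigma$. Apply (2.1), which holds equally for $\bigoplus M_{d_i}$, to the saturation of $K(\tau)$. This gives
$$\Phi(\tau)\ge d-n-1-\gamma-n\tau+\int_\tau^\infty\operatorname{rk}\big(K/K(\sigma)\big)\,d\sigma.$$

Vector fields in $K$ fix the point of $\mathbb P^n$. So differentiating coefficients along them defines $\mathcal O_Y$-linear maps $K\otimes I_k(t)\to M_k/I_k(t)$. The induced maps
$$K(\sigma)\otimes I_k(t)\to N_k(t+\sigma)$$
vanish, because the source has slopes at least $-t-\sigma$.

The group action maps $M_1^{\oplus(n+1)}\subset\mathfrak{gl}_{n+1}\otimes\mathcal O_Y$ into $K$. By equivariance, $v$ acts on $I_k(t)$, modulo $I_k(t)$, as the derivation $-v$. Thus the preimage of $K(\sigma)$ lies in $\mathfrak a(\sigma)$. Hence $\kappa(\sigma)\le\operatorname{rk}(K/K(\sigma))$. ∎

## 4. Many forms of small height

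In §§4–5 we fix $c$ and consider a sequence of data $(n,d_1,\dots,d_c,x,\varepsilon)$ with $n\to\infty$, $\varepsilon\to0$ and $d\ge n+2$. We assume that
$$\Phi(\tau)\ge b-n\tau+\int_\tau^\infty\kappa\quad\text{for all }\tau>0,\qquad b=(1-\varepsilon)(d-n-1).\tag{V}$$
Asymptotic notation refers to this sequence, and we pass freely to subsequences. The letters $s,s_0,s_1,s_2$ denote fixed positive numbers.

Since $\Phi(1)=0$, we have $b\le n$. Hence
$$d=O(n),\qquad b=d-n-o(n),\qquad b\ge1-o(1).$$

**Proposition 4.1.** *Along a subsequence, there is $J\subset M_{d_1}$ with $h(J)=o(n)$ such that one of the following holds.*

* **(A)** $\operatorname{codim}J=o(n^2)$.
* **(B)** *$\operatorname{codim}J=O(n^2)$ and $\mu=O(1/n)$. Moreover, there is $s^*\in[1,\infty)$ such that $\delta_2(s/n)\to0$ for $s<s^*$, and $\Phi_1(s/n)\to0$ for $s>s^*$.*

*Proof.* We will take $J=I_{d_1}(\tau)$ for a suitable $\tau$. By (2.1),
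$$h(J)+\tau\operatorname{codim}J\le d-\Phi(\tau).\tag{4.1}$$
Since $\Phi\le\sum D_{d_i}$, Lemma 2.2 gives:
$$\text{if }\mu/\tau\text{ is bounded and }\Phi(\tau)\to\infty,\text{ then }\delta_1(\tau)\to0\text{ and }\delta_2(\tau)\to0.\tag{4.2}$$

**Case A: $n\mu\to\infty$.** Take $\tau=\mu/4$. By (V) and the terms $i=1$ of (3.1), we have $\Phi(\tau)\ge n\mu/2-1\to\infty$. So $\delta_1(\tau)\to0$.

Let $j=\#\{i:\mu_i>\tau\}$, so that $j\le4/\mu=o(n)$. Apply (V) at $1/n$, keeping the terms $i\le j$ of (3.1):
$$\Phi(1/n)\ge b-1+n(1-\delta_1(\tau))-2j=d-o(n).$$
By (4.1), $J=I_{d_1}(1/n)$ satisfies (A).

**Case B: $n\mu$ is bounded.** We may assume that $\Phi(s/n)$ has a limit in $[0,\infty]$ for each rational $s$. Since $\Phi(\mu)=0$, there is a finite $s^*\ge0$ such that $\Phi(s/n)$ tends to infinity for $s<s^*$ and is bounded for $s>s^*$.

*Step 1: a lower bound for $\kappa$.* Fix $s<s_1$, and put $\tau=s_1/n$ and $\sigma_0=(s_1-s)/n$. For $0\le i\le n$ define
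$$\mathcal P_i=\frac{\partial}{\partial z_i}\Big(I_2(\sigma_0)\cap L[z_0,\dots,z_i]\Big)\subset\langle z_0,\dots,z_i\rangle.$$
Let $t_i$ be the codimension of this inclusion. The $\mathcal P_i$ are the graded pieces of $I_2(\sigma_0)$ for a constant filtration of $S_2$. Hence
$$\sum t_i\le1+2/\sigma_0=O(n),\qquad\sum h(\mathcal P_i)\le\delta_2(\sigma_0)\le\delta_2(\tau)\le2.\tag{4.3}$$

For a linear form $P$, let $\rho(P)$ be the rank of multiplication by $P$ from $M_1$ to $N_2(\tau)$. If $v\in\mathfrak a(s/n)$ has $\ell_0=\dots=\ell_{i-1}=0$, then $\ell_i\mathcal P_i\subset I_2(\tau)$. Filtering $\mathfrak a(s/n)$ by the first nonzero coefficient gives
$$\kappa(s/n)\ge\sum_i\max_{P\in\mathcal P_i}\rho(P).\tag{4.4}$$

*Step 2: $s^*\ge1$.* Take $s<s_1<1$ in Step 1. By (V), $\Phi(\tau)\ge1-s_1-o(1)$. It follows that $D_2(\tau)\ge\theta$ for some constant $\theta\in(0,1]$. Indeed, either $\delta_2(\tau)\le1$, or Lemma 2.2 applies with bounded $q$.

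Fix $\beta>0$ with $\beta n\mu\le\theta/2$. By (4.3), at least $\beta n/2$ of the indices $i\ge(1-\beta)n$ satisfy $t_i=O(1)$ and $h(\mathcal P_i)=O(1/n)$.

For such $i$, the space $U=\mathcal P_i\cap M_1$ has codimension at most $\beta n+O(1)$ in $M_1$. So
$$h(U)\ge1-\mu\operatorname{codim}U\ge1-\theta/2-o(1).$$
In particular $U\ne\mathcal P_i$. The zero divisor of $\mathcal P_i\to\mathcal O(1)$ then has degree
$$1+h(\mathcal P_i)-h(U)\le\theta/2+o(1).$$
Choose $P,P'\in\mathcal P_i$ by (F4). Since $\nu(P)\le\rho(P)(\mu+h(P))$, Lemma 2.1 gives
$$\theta\le\theta/2+o(1)+(\rho(P)+\rho(P'))\cdot O(1/n).$$
By (4.4), $\kappa(s/n)$ is at least a positive constant times $n^2$. Now (V) gives $\Phi(s_0/n)\to\infty$ for every $s_0<s$. Hence $s^*\ge1$.

By (4.2), $\delta_1(s/n)$ and $\delta_2(s/n)$ tend to $0$ for every $s<s^*$.

*Step 3: $\Phi_1(s/n)\to0$ for $s>s^*$.* Suppose instead that $\Phi_1(s/n)\ge\theta>0$ along a subsequence. Fix $s_1\in(s^*,s)$. By (V) and (3.1),
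$$\sum_l\Phi_1(s_1/n+\mu_l)=O(1).$$
So only $O(1)$ of the $\mu_l$ are at most $(s-s_1)/n$. For $s_0<1$ we also have $\delta_1(s_0/n)\to0$. Together these show that only $o(n)$ of the $\mu_l$ are at most $s_0/n$. Therefore
$$1=\sum\mu_l\ge s_0-o(1)+\Phi_1(s_0/n)\ge s_0+\theta-o(1).$$
This is false when $s_0>1-\theta$.

*Step 4: the sharp bound for $\kappa$.* Take $s<s_1<s^*<s_2$, and use Step 1 again. The rank $j$ of $N_1(\tau)$ is at least $(1-\delta_1(\tau))/\mu$, hence at least a positive constant times $n$. Order the coordinates so that $z_0,\dots,z_j$ are independent modulo $I_1(\tau)$.

Since $\delta_2(\tau)\to0$, (4.3) shows that all but $o(n)$ indices $i$ satisfy
$$h(\mathcal P_i)=o(1/n)\ \text{ uniformly},\qquad t_i<\min(i,j).$$
For these $i$, the second condition gives $\mathcal P_i\not\subset I_1(\tau)$. The slopes of $\mathcal P_i$ exceed $-\tau$, so also $\mathcal P_i\not\subset M_1$. By (F4), choose $P\in\mathcal P_i$ with $P(x)\ne0$ and $h(P)=o(1/n)$.

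The space $U=\{\ell\in S_1:\ell P\in I_2(\tau)\}$ lies in $M_1$, with codimension $\rho(P)$. The bundle $(S_1/U)\otimes\langle P\rangle$ injects into the nef bundle $S_2/I_2(\tau)$. Hence
$$h(U)\le\delta_2(\tau)+(n+1)h(P)=o(1).$$
By (2.1) and Step 3 at $s_2/n$, we get $\rho(P)\ge(1-o(1))n/s_2$. So (4.4) gives
$$\kappa(s/n)\ge(1-o(1))\,n^2/s_2.$$

For $s_0<s$, (V) now gives
$$\Phi(s_0/n)\ge d-n+\frac{s-s_0}{s_2}\,n-o(n).$$
Letting $s$ and $s_2$ tend to $s^*\geq1$, we obtain $d-\Phi(s_0/n)\le s_0n+o(n)$ for every $s_0<1$. Finally, let $s_0$ tend to $0$ slowly enough that $d-\Phi(s_0/n)\le 2s_0n$. By (4.1), $J=I_{d_1}(s_0/n)$ has height $o(n)$ and codimension at most $2n^2$. ∎

## 5. A curve through $x$

Adjoin indeterminates $u=(u_{\alpha i})$, with $0\le\alpha\le3$ and $0\le i\le n$, to the constants. Put $y_\alpha=\sum_iu_{\alpha i}z_i$. The projections of $x$ by $(y_0,y_1,y_2)$ and by $(y_0,\dots,y_3)$ both have height $1$. We write $y(x)$ for either.

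A form $G(y)$ over $L(u)$ can be scaled to have coprime coefficients in $L[u]$. We then call it *normalized*. By Gauss's lemma, $h(G)$ is then the height of the vector of all coefficients of $G\in L[u,y]$. In particular, differentiation in $u$ or $y$ does not increase this height.

The next lemma uses Kronecker's device of differentiating a generic projection.

**Lemma 5.1.** *Suppose that $y(x)\in\mathbb P^2$ lies on an integral curve over $\overline{L(u)}$ of degree $a$ and height $h$, with $6ah<1$. Then $x$ lies on a geometrically integral curve $\Gamma\subset\mathbb P^n_L$ of degree $a$ and height $h$.*

*Proof.* By (F2), the plane curve equals all its conjugates. So it has a normalized equation $G(u;y)$. Some partial derivative, say $G'=\partial G/\partial y_2$, is nonzero. By (F2), $G'$ does not vanish at $y(x)$. Put $Q(z)=G(u;uz)$ and
$$Q_i=\frac{\partial Q}{\partial u_{2i}}=z_iG'(y)+\frac{\partial G}{\partial u_{2i}}(y)\qquad(3\le i\le n).$$
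Since $x$ does not depend on $u$, these forms and all their $u$-derivatives vanish at $x$.

Use $y_0,y_1,y_2,z_3,\dots,z_n$ as coordinates. Near $x$, the equations $Q=Q_3=\dots=Q_n=0$ define a smooth curve. Let $\Gamma$ be the closure of its component through $x$. It is geometrically integral and projects birationally to the plane curve.

Let $\partial=\partial/\partial u_{\alpha l}$. Each of $\partial Q$ and $\partial Q_i$ has degree at most two in $z_3,\dots,z_n$. Eliminate these variables using the equations $Q_i=0$, and multiply by $(G')^2$. The result is a form in $y$ of degree at most $3a$. Its coefficients are cubic forms, over $\mathbb C(u)$, in the coefficients of $G$. It thus has height at most $3h$, and it vanishes at $y(x)$. By (F2) it is divisible by $G$.

So the ideal of $\Gamma$ is stable under every $\partial$, and $\Gamma$ is defined over $L$. The projection $y$ is then generic for the closure of $\Gamma$ in $C\times\mathbb P^n$. It is a birational morphism on this surface, so it preserves degree and height. ∎

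**Proposition 5.2.** *In the situation of Proposition 4.1, for large $n$, the point $x$ lies on a geometrically integral curve $\Gamma\subset\mathbb P^n_L$ with $h(\Gamma)=o(1/n)$. Let $a$ be its degree and $j$ the dimension of its span. Then $a=o(n)$ in case (A), and $a=(1+o(1))j$ in case (B).*

*Proof.* Put $m=d_1$, so that $n/c\le m=O(n)$. Write $\mathrm{HF}$ for Hilbert functions.

*Step 1.* We find an integral curve $\Gamma_0$ over $\overline{L(u)}$ through $y(x)$, lying in $\mathbb P^2$ in case (A) and in $\mathbb P^3$ in case (B), such that
$$h(\Gamma_0)=o(1/n),\qquad \mathrm{HF}_{\Gamma_0}(m)\ge a_0m/2,\quad\text{where }a_0=\deg\Gamma_0.\tag{5.1}$$

In case (A), the forms in $y_0,y_1,y_2$ that belong to $J$ make up a space of dimension at least $m^2/2-o(n^2)$ and height $o(n)$. By (F3), this space contains a nonzero form of height $o(1/n)$. An irreducible factor through $y(x)$ satisfies (5.1).

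In case (B), put $k=\lfloor m/4\rfloor$. Let $J'$ be the space of forms $G(y_0,\dots,y_3)$ of degree $k$ with $y_0^{m-k}G\in J$. It has codimension $O(n^2)$, and height at most $\eta^2n$ for some positive $\eta\to0$. By (F3) and factorization, there is an irreducible form $G_1$ through $y(x)$ of degree $k_1\le k$ and height $o(1/n^2)$.

Put $\sigma=\eta/(nk_1)$, and let $E\subset J'$ be the piece with slopes greater than $-\sigma$. Among the forms of degree $k$ in $y$,
$$\operatorname{codim}E\le O(n^2)+\eta n^2k_1.$$
In particular $E\ne0$.

We claim that $G_1$ does not divide every member of $E$. Otherwise, the greatest common divisor $G$ of $E$ vanishes at $y(x)$. It is defined over $L(u)$, has degree $k_2\ge k_1$, and has height less than $\sigma$. Moreover
$$\operatorname{codim}E\ge\binom{k+3}3-\binom{k-k_2+3}3\ge k_2k^2/6.$$
Hence $k_2=O(1)$.

Replacing $G$ by a suitable derivative, we may assume that $G$ vanishes at $y(x)$ and that some $\partial G/\partial y_\alpha$ does not. Normalize $G=\sum_\beta G_\beta(u)y^\beta$, and differentiate the identity $G(u;ux)=0$ in each $u_{\alpha i}$. This shows that $x$ lies in the span of the vectors $(\partial G_\beta/\partial u_{\alpha i})_{0\le i\le n}$. There are $O(1)$ of these vectors, each of height $o(1)$. Their annihilator is a subspace of $M_1$ of bounded codimension and height $o(1)$. By (2.1) at $\tau=\mu$, this contradicts $\mu=O(1/n)$. The claim follows.

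By (F3) there is $G_2\in E$ of height less than $\sigma$ that is not divisible by $G_1$. Let $\Gamma_0$ be a component of $\{G_1=G_2=0\}$ through $y(x)$. By (F2),
$$h(\Gamma_0)\le k\,h(G_1)+k_1\sigma=o(1/n).$$
A general plane section of $\Gamma_0$ is part of a complete intersection of type $(k_1,k)$. It therefore imposes $a_0$ independent conditions in every degree at least $2k$. Summing over the degrees from $2k$ to $m$ gives (5.1).

*Step 2.* By (F2), every form in $y$ that lies in $J$ and has height less than $1/(2a_0)$ vanishes on $\Gamma_0$. By (F3) and (5.1),
$$a_0m/2\le1+\operatorname{codim}J+2a_0h(J).$$
Thus $a_0=o(n)$ in case (A), and $a_0=O(n)$ in case (B).

In case (B), project $\Gamma_0$ to $\mathbb P^2$ by dropping $y_3$. The image is a curve, because the line joining $y(x)$ to the centre has height $1$. Projection from a constant point increases neither degree nor height.

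In both cases, Lemma 5.1 now gives $\Gamma$ with $a\le a_0$ and $h(\Gamma)=o(1/n)$. This finishes case (A).

*Step 3: case (B).* The span $\Lambda$ of $\Gamma$ is spanned by the points of two general constant hyperplane sections. So $h(\Lambda)\le2h(\Gamma)=o(1)$. Apply (2.1) to $\Lambda^\perp\subset M_1$ at $s/n$, for each $s>s^*$. This gives
$$j\ge(1-o(1))\,n/s^*.$$

Fix $s_0$ with $as_0/n\le1/4$. By (F2) and (F3), all of $I_2(s_0/n)$ vanishes on $\Gamma$. For $s<s^*$, the number of minima of $M_2$ exceeding $s_0/n$ is at most
$$2n/s+n\,\delta_2(s/n)/s_0=2n/s+o(n).$$
Hence $\mathrm{HF}_\Gamma(2)\le(2+o(1))n/s^*\le(2+o(1))j$. On the other hand, Castelnuovo's inequality
$$\mathrm{HF}_\Gamma(k)-\mathrm{HF}_\Gamma(k-1)\ge\min\big(a,\ k(j-1)+1\big)\tag{5.2}$$
gives $\mathrm{HF}_\Gamma(2)\ge j+1+\min(a,2j-1)$. Therefore $a=(1+o(1))j$. ∎

## 6. Curves of low degree

**Lemma 6.1.** *Let $X$ be very general with $d\ge n+2$. Let $\Gamma\subset X$ be an integral complex curve of degree $a$ spanning a $\mathbb P^j$, and put $t=a-j$. Suppose that $n\ge2(c+1)a$ or that $j\ge(c+5)t$. Then $t=0$ and $a\le a_{\max}$.*

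*Proof.* Since $X$ is very general, any constructible family of curves in $\mathbb P^n$ that is defined over $\mathbb Q$ and contains $\Gamma$ has dimension at least $\sum_i\mathrm{HF}_\Gamma(d_i)$. If $t=0$, this reads $(n+1)(a+1)-4\ge ad+c$, which says $a\le a_{\max}$.

Suppose that $t\ge1$, so that $j\ge2$. Let $g$ be the geometric genus, and put
$$\pi=\sum_{k\ge0}(t-k(j-1))_+\le t(t+1)/2.$$
By (5.2), $g\le\pi$ and $\mathrm{HF}_\Gamma(k)\ge ak+1-\pi$ for all $k$.

Put $\iota=\min(g,1)$. The curves with these invariants form a family of dimension at most
$$(j+1)(n-j)+(3a+g-1)+(j-2)(a+1-\iota).$$
The first term counts the span. The second counts a birational plane projection, by the dimension of the Severi variety. The third counts the remaining $j-2$ coordinates. Comparing the two bounds and using $d\ge n+2$, we get
$$(n-j)(t-1)+t+c+3\le c\pi+g-(j-2)\iota.\tag{6.1}$$

Assume first that $n\ge2(c+1)a$. For $t=1$, the right side of (6.1) is at most $c+1$. For $t\ge2$, it is at most $2(c+1)t(t-1)\le(n-j)(t-1)$. Both bounds contradict (6.1).

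Assume now that $j\ge(c+5)t$, so that $\pi=t$. If $g\ge1$, the right side of (6.1) is negative. So $g=0$, and $\Gamma$ is given by a base-point-free subspace $W\subset H^0(\mathbb P^1,\mathcal O(a))$ of codimension $t$.

If $W\cdot W=H^0(\mathcal O(2a))$, then $\mathrm{HF}_\Gamma(k)=ak+1$ for all $k\ge2$. Then (6.1) holds with right side $0$, which is impossible.

Otherwise $W$ is isotropic for a nonzero Hankel form on $H^0(\mathcal O(a))$. This form has rank at most $2t$, and its image meets $W^\perp$ nontrivially. By Sylvester's theorem, that image is the span of a divisor of degree at most $2t$ on the rational normal curve in $\mathbb P^a$. So $\mathbb P(W^\perp)=\mathbb P^{t-1}$ meets a fixed secant variety of dimension at most $4t-1$. This condition has codimension at least $a-5t+2\ge ct$ in the choice of $W$. Again (6.1) holds with right side $0$, a contradiction. ∎

## 7. Proof of Theorem 1.1

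**Proposition 7.1.** *There are $n_0$ and $\varepsilon>0$, depending only on $c$, with the following property. If $n\ge n_0$, $X$ is very general with $d\geq n+2$, and $x:C\to X$ satisfies (V), then $x$ lies on a rational normal curve $\Gamma\subset X_L$ of degree at most $a_{\max}$. In particular $x(C)\subset R(X)$.*

*Proof.* Otherwise there is a sequence of counterexamples with $n\to\infty$ and $\varepsilon\to0$. Proposition 5.2 gives $\Gamma$ along a subsequence. The forms $F_i$ have height $0$ and vanish at $x$, and $d_ih(\Gamma)\to0$. By (F2), $\Gamma\subset X_L$ for large $n$. Lemma 6.1 applies to the fibre of $\Gamma$ over a general point of $C$. It shows that $\Gamma$ is a rational normal curve of degree at most $a_{\max}$, a contradiction. ∎

Together with Proposition 3.1, this gives the following. If $f:Y\to X$ is as in that proposition and $f(Y)\not\subset R(X)$, then
$$K_Y\cdot A^{r-1}\ge\varepsilon\,f^*K_X\cdot A^{r-1}\tag{7.1}$$
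for every ample $A$, and hence for every nef $A$. The case $r=1$ is **part (1)**.

### Part (2)

Let $f:\widetilde Y\to Y\not\subset R(X)$ be a resolution. By part (1), $Y$ is not uniruled. So $K_{\widetilde Y}$ is pseudoeffective by [BDPP].

For rational $t>0$, choose a klt boundary $\Delta\sim_{\mathbb Q}tf^*H$. Then $K_{\widetilde Y}+\Delta$ is big, so the pair has a minimal model by [BCHM]. On a common resolution $Y'$, let $A$ be the pullback of the log canonical divisor of that model. It is nef and big, with
$$A^r=\operatorname{vol}(K_{\widetilde Y}+tf^*H).$$
The projection formula gives $K_{Y'}\cdot A^{r-1}\le A^r$. By (7.1) and the Khovanskii–Teissier inequality,
$$A^r\ge\varepsilon\,(K_X^r\cdot Y)^{1/r}(A^r)^{(r-1)/r}.$$
So $A^r\ge\varepsilon^rK_X^r\cdot Y$. Let $t\to0$ and use the continuity of the volume.

### Part (3)

Let $x:C\to X$ be the normalization of a curve of genus $g\le1$. Propositions 3.1 and 7.1 give a rational normal curve $\Gamma\subset X_L$ through $x$, of degree $a\le a_{\max}<n$. Put $h=h(\Gamma)$.

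If $h=0$, the closure of $\Gamma$ maps onto a curve in $\mathbb P^n$. Then $\Gamma$ is constant and equals $x(C)$, as required. Suppose that $h>0$. We show that
$$\frac{2g-2}e\ge\Big(\binom{d_1}2-15n\Big)h.\tag{7.2}$$
Since $d_1\ge n/c$, this is a contradiction for large $n$.

*Heights of the ideal.* Cut $\Gamma$ by three general hyperplanes defined over $\mathbb Q$. This gives $3a$ distinct points $p_i$ over a finite cover $C'\to C$. The heights of the points in each section have sum $h$.

Each section projects injectively onto the roots of a binary form of degree $a$ and height at most $h$. Its discriminant has a zero divisor of degree at most $2ah$. So we may take $C'\to C$ branched over a reduced divisor $\Sigma$ of degree at most $6ah$.

A quadric through all the $p_i$ contains $\Gamma$, so $h(I_\Gamma(2))\le6h$. The quadrics generate the ideal in degrees at least two. Hence all slopes of $I_\Gamma(d_i)$ are at least $-6h$.

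Next take one section $p_1,\dots,p_a$. These points are linearly independent, and $p_1\wedge\dots\wedge p_a$ vanishes on a divisor of degree at most $h$. The Veronese wedge $p_1^k\wedge\dots\wedge p_a^k$ vanishes to no higher order at any place. To see this, contract with the $(k-1)$st power of a linear form that is a unit on each $p_i$ at that place. So the span of the $p_i^k$ has height at least $(k-1)h$.

Since $\Gamma$ is projectively normal, restriction to the hyperplane gives
$$h(I_\Gamma(k))-h(I_\Gamma(k-1))\ge(k-1)h.$$
Therefore $h(I_\Gamma(d_1))\ge\binom{d_1}2h$.

*Deformations.* Spread out all these data over a base étale over $\mathbb S$, keeping the hyperplanes constant. Let $\mathcal C$ be the total space of the curves $C$, and put $T=T_{\mathcal C}|_C$. It has rank $\dim\mathbb S+1$ and degree $(2-2g)/e$. Let $T'\subset T$ be the saturated kernel of the generic deformation map $T\to H^0(N_{\Gamma/\mathbb P^n})$.

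Since $\Gamma$ is cut out by quadrics, $H^0(N_{\Gamma/\mathbb P^n}(-3))=0$. So a vector field fixes $\Gamma$ exactly when it fixes every $p_i$. Vector fields tangent to the spread-out branch divisor lift to the cover. They form a subsheaf of $T$ of colength $\deg\Sigma$. This subsheaf maps to the nef bundle $\bigoplus p_i^*T_{\mathbb P^n}$, of degree $3(n+1)h$, with generic kernel $T'$. Hence
$$\deg T'\ge\frac{2-2g}e-6ah-3(n+1)h\ge\frac{2-2g}e-9nh.$$

On the other hand, differentiating $F$ maps $T'$ into $\bigoplus I_\Gamma(d_i)$. This map is injective, because $\Gamma$ varies along $C$. Its corank is at most
$$(n+1)(a+1)-5-(ad+c)\le n.$$
So its cokernel has degree at least $-6nh$, and
$$\deg T'\le-\binom{d_1}2h+6nh.$$
The two bounds on $\deg T'$ give (7.2). This completes the proof of Theorem 1.1. ∎
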